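# The Tracy–Widom law to all orders for generalized Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic expansion, to every order in $N$, for the distribution function of the largest eigenvalue of a real or complex generalized Wigner matrix. The entries may be discrete. After an explicit shift of the edge, the distance to the Tracy–Widom law is of order exactly $N^{-2/3}$, and we compute the leading correction. The best previous bound was $N^{-1/3+\varepsilon}$. We also obtain a local limit theorem at every polynomial scale. The expansion is new even for the GOE.

## 1. Introduction

### 1.1 The model and earlier results

Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix with independent centered entries $H_{ab}$, $a\le b$. Put $\alpha=2/\beta$ and $\sigma=\alpha-1$. We assume the following.

- **(A1)** There is a symmetric matrix $S$ with row sums $1$ and $c_0\le NS_{ab}\le C_0$, where $0<c_0<1$, such that $\mathbb E|H_{ab}|^2=S_{ab}$ for $a\ne b$. Also $\mathbb EH_{aa}^2\le C_0/N$.
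- **(A2)** $\mathbb E|H_{ab}|^p\le C_p(\mathbb E|H_{ab}|^2)^{p/2}$ for all $p\ge2$.
- **(A3)** If $\beta=2$, then $\mathbb EH_{ab}^2=0$ for $a\ne b$.

This includes the model of [SX2], matrices with zero diagonal, and the GOE or GUE, which we denote by $G$. Order the eigenvalues as $\lambda_1\ge\lambda_2\ge\cdots$ and fix $j\ge1$. Let $F$ be the limiting distribution function of $N^{2/3}(\lambda_j(G)-2)$ [TW1, TW2, RRV]. For $j=1$ this is the Tracy–Widom law.

Bourgade, Erdős and Yau [BEY] proved that generalized Wigner matrices have the same limit. Bourgade [Bou] obtained the rate $N^{-2/9+\varepsilon}$. Schnelli and Xu [SX1, SX2] improved it to $N^{-1/3+\varepsilon}$, which to our knowledge is the best known bound; see [BSX] for sparse matrices. They asked in [SX2] whether a shift of the edge gives a better rate, and noted that the optimal rate is unknown even for Gaussian entries with a variance profile. Simulations of Forrester and Trinh [FT] suggested the rate $N^{-2/3}$.

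More is known for invariant ensembles. Johnstone and Ma [JM] proved the rate $N^{-2/3}$ for the GUE and for the GOE of even dimension. Choup [Ch] found the first GUE correction. Liu, Mao and Zhang [LMZ] proved that a full expansion exists for a class of unitary invariant ensembles. Bornemann [Bo1, Bo2] conjectured that all Gaussian correction terms are linear combinations of derivatives of $F$ with rational polynomial coefficients. He verified this for ten GUE terms; his GOE expansion is conditional on hypotheses.

### 1.2 Results

Let $\Pi_{ab}=1/N$, $T=S-\Pi$ and $\Theta=T(1-T)^{-1}$. By (A1), $\|T\|\le1-c_0$, and hence
$$|(T^l)_{ab}|\le C(1-c_0)^l/N\quad(l\ge1),\qquad|\Theta_{ab}|\le C/N.\tag{1.1}$$
Define the bounded quantities
$$\kappa=\sum_{a\ne b}\big(\mathbb E|H_{ab}|^4-(1+\alpha)S_{ab}^2\big),\qquad\tau=\sum_a\big(\mathbb EH_{aa}^2-\alpha S_{aa}\big),$$
$$\gamma=\kappa+\tau+\sigma\operatorname{Tr}\frac{T}{1-T},\qquad v=2\kappa+\tau+\alpha\operatorname{Tr}\frac{T}{(1-T)^2},$$
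and put
$$\zeta_N=N^{2/3}\Big(\lambda_j(H)-2-\frac{\gamma-\sigma/2}{N}\Big).$$
All estimates below are for sufficiently large $N$, uniformly over matrices satisfying (A1)–(A3).

**Theorem 1.** For every $M\ge4$ there are linear differential operators $\mathcal L_4,\dots,\mathcal L_M$ with polynomial coefficients such that
$$\sup_{s\in\mathbb R}\Big|\mathbb P(\zeta_N\le s)-F(s)-\sum_{q=4}^MN^{-q/6}\mathcal L_qF(s)\Big|\le C_MN^{-(M+1)/6}.$$
The first one is
$$\mathcal L_4F=\frac{s^2}{20}F'+\Big(\frac v2-\frac3{20\beta}\Big)F''.$$
The orders, degrees and coefficients of the $\mathcal L_q$ are bounded uniformly in $N$. The operators do not depend on $j$, and they depend on $H$ only through entry moments of bounded order.

If the law of $H$ is invariant under permutations of the indices, and the laws of $\sqrt NH_{11}$ and $\sqrt NH_{12}$ are fixed, then the coefficients are polynomials in $N^{-1/2}$. Collecting powers then gives an expansion with terms independent of $N$.

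**Corollary 2.**

(i) *Optimal rate.* There are $c,C>0$ such that
$$cN^{-2/3}\le\inf_{a>0,\,b\in\mathbb R}\sup_s|\mathbb P(\zeta_N\le as+b)-F(s)|\le\sup_s|\mathbb P(\zeta_N\le s)-F(s)|\le CN^{-2/3}.$$

(ii) *Local limit theorem.* For every $D$ and every interval $\mathcal I$ of length at least $N^{-D}$,
$$\mathbb P(\zeta_N\in\mathcal I)=\int_{\mathcal I}F'+O_D(|\mathcal I|N^{-2/3}).$$

For example, if all $H_{ab}$, $a\le b$, are independent uniform signs divided by $\sqrt N$, then
$$\mathbb P\Big(N^{2/3}\big(\lambda_1-2+\tfrac7{2N}\big)\le s\Big)=F(s)+\frac{s^2F'(s)-53F''(s)}{20N^{2/3}}+O(N^{-5/6}).$$

For the Gaussian ensembles put $F_N(s)=\mathbb P(N^{2/3}(\lambda_j(G)-2)\le s)$.

**Theorem 3.** For every $M$ there are operators $\mathcal Q_q=\sum_{k=1}^qP_{qk}(s)\partial_s^k$, with $P_{qk}\in\mathbb Q[s]$ independent of $N$ and $j$, such that uniformly on $\mathbb R$
$$F_N=F+\sum_{q=1}^MN^{-q/3}\mathcal Q_qF+O(N^{-(M+1)/3}).$$
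Here $\mathcal Q_1=\frac\sigma2\partial_s$ and $\mathcal Q_2=\frac{s^2}{20}\partial_s+(\frac{\sigma^2}8-\frac{3\alpha}{40})\partial_s^2$. On $|s|\le\sqrt N$ the error bound persists after applying any $s^i\partial_s^k$.

This proves the linear structure conjectured by Bornemann, to all orders, for the GOE and GUE. The first correction agrees with his formulas. We do not prove his further prediction that only even powers occur after replacing $N$ by $N-\sigma/2$.

### 1.3 Method and inputs

The proof has two main ideas.

1. The probability $\mathbb P(\lambda_j(H+V)\le x)$ is, up to an error $N^{-D}$, a slowly varying function of a finite-rank perturbation $V$ (Section 2). This replaces Cramér's condition. We use decoupling of characteristic functions, as in local limit theorems for subgraph counts [Be, SS].
2. By Sylvester's law of inertia, this probability satisfies a loop equation. It reduces every derivative in the matrix entries to derivatives in $x$ (Section 3).

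The cumulant method goes back to [KKP]. Our use of unbalanced indices and of the spectral gap of $S$ follows [SX1, SX2]. The shift by the fourth cumulant appears in [LS] for sparse matrices. The equations of Section 5 are relatives of the Virasoro constraints [AvM].

We say that an event holds *with overwhelming probability* if it fails with probability $O(N^{-D})$ for every $D$. Besides the Gaussian limit theorem, our only random matrix input is the following case of the local law and rigidity [EYY; EKYY, Theorems 2.3 and 7.6]. Let $\eta=N^{-2/3}$. For fixed $k$ and $\varepsilon>0$, and for $|x-2|\le N^\varepsilon\eta$, with overwhelming probability
$$|\lambda_k(H)-2|\le N^\varepsilon\eta,\qquad\max_{a,b}\big|(x+i\eta-H)^{-1}_{ab}-\delta_{ab}\big|\le N^{-1/3+\varepsilon}.\tag{1.2}$$

These references require the variances in each row to sum exactly to $1$, while ours sum to $1+O(1/N)$. This makes no difference. By (1.1), $(1+S)^{-1}$ is bounded on $\ell^\infty$. The contraction principle therefore gives a diagonal matrix $Y=1+O(1/N)$ for which $YHY$ has exact row sums, and the spectral gap persists. With overwhelming probability $\|YHY-H\|=O(1/N)$. By the resolvent and Ward identities, the resolvent entries in (1.2) then change by $O(N^{-2/3+\varepsilon})$.

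## 2. Smoothness at all polynomial scales

For self-adjoint $W$ with $\|W\|<1$, put
$$U=1+W,\qquad V(W)=1-U^{-1}.$$
We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

**Proposition 4.** Fix $n_0$ and $D$. Let $I_0$ be a set of at most $n_0$ indices. Let $H^\circ$ be obtained from $H$ by replacing its $I_0\times I_0$ block with a deterministic self-adjoint block whose entries are bounded by $N^{-1/3}$. Let $W$ range over self-adjoint matrices supported on $I_0\times I_0$ with $\|W\|<1$. For every $x\in\mathbb R$ there is a smooth function $\widetilde\psi$ such that
$$\big|\mathbb P(\lambda_j(H^\circ+V(W))\le x)-\widetilde\psi(W)\big|\le N^{-D},\qquad\|\widetilde\psi^{(k)}(W)\|\le C_kN^{-k/25}\quad(k\ge1).$$
Moreover, for each fixed $\varepsilon>0$, the probability is within $N^{-D}$ of $\mathbf 1_{x>2}$ when $|x-2|\ge N^\varepsilon\eta$.

*Proof.* Take $\varepsilon$ small in terms of $D$, and first assume $|x-2|\le N^\varepsilon\eta$. In this proof, $\lesssim$ allows a factor $N^{C\varepsilon}$ with $C$ independent of $\varepsilon$. Set
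$$m=\lceil N^{1/8}\rceil,\qquad\theta=N^{-1/20},\qquad L=\lceil N^{10\varepsilon}\rceil.$$

**Step 1: reduction to a small matrix.** Choose $I\supset I_0$ with $|I|=m$, and write
$$H^\circ=\begin{pmatrix}B&X^*\\X&H'\end{pmatrix},$$
where $B$ is the $I\times I$ block. For $z=x+i\eta$ and $\mathcal G=(z-H)^{-1}$ we have
$$(z-H')^{-1}=\mathcal G_{I^cI^c}-\mathcal G_{I^cI}(\mathcal G_{II})^{-1}\mathcal G_{II^c}.$$
So (1.2) and interlacing give, with overwhelming probability,
$$\max_a|(z-H')^{-1}_{aa}-1|\le2N^{-1/3+\varepsilon},\qquad\lambda_1(H')\le2+N^{\varepsilon/2}\eta.\tag{2.1}$$
Condition on such an $H'$.

Let $\Lambda$ be the diagonal matrix of the $r$ eigenvalues of $H'$ above $x-\eta$, and let $Q$ have the corresponding orthonormal eigenvectors as columns. Let $R$ equal $(x-H')^{-1}$ on the orthogonal complement of these eigenvectors, and zero on their span.

The eigenvalues $\mu$ in $\Lambda$ satisfy $|z-\mu|\le3N^\varepsilon\eta$. The others satisfy $(x-\mu)^{-2}\le2|z-\mu|^{-2}$ and $|(x-\mu)^{-1}-(z-\mu)^{-1}|\le2\eta|z-\mu|^{-2}$. Comparing with the imaginary part in (2.1) gives
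$$(QQ^*)_{aa}\le18N^{-1+3\varepsilon},\quad r\le N^{4\varepsilon},\quad(R^2)_{aa}\lesssim N^{1/3},\quad|R_{aa}-1|\lesssim N^{-1/3}.\tag{2.2}$$

We also condition on all random entries of $B$ and $X$ being bounded by $N^{-1/2+\varepsilon}$. This event has overwhelming probability. The conditioning preserves independence and changes each fixed moment by less than any power of $N$. These changes do not affect the estimates below, and we ignore them.

Put
$$Z=Q^*X,\qquad\mathcal E=B+X^*RX+1-x,$$
and denote columns by $Z_i$ and $X_i$. By (2.2), $\mathbb EX_i^*RX_i=\sum_{a\notin I}S_{ai}R_{aa}$ differs from $1$ by $\lesssim N^{-1/3}$, and $\|R\|_2\lesssim N^{2/3}$. The Hoeffding and Hanson–Wright inequalities [RV] show that, outside an event of probability $e^{-L^3}$,
$$\max_i\|Z_i\|\lesssim N^{-1/2},\qquad\|\mathcal E\|\lesssim mN^{-1/3}.\tag{2.3}$$
In particular $\|\mathcal E\|\le N^{-1/5}$ on (2.3).

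In $x-H^\circ-V(W)$, eliminate the positive block on which $x-H'\ge\eta$. The $I\times I$ block becomes $U^{-1}-\mathcal E$, which is positive on (2.3). Eliminate it too. We conclude that on (2.3), $\lambda_j(H^\circ+V(W))\le x$ if and only if the $r\times r$ matrix
$$A=\Lambda-x+ZU(1-\mathcal EU)^{-1}Z^*\tag{2.4}$$
has fewer than $j$ positive eigenvalues.

This proves the last assertion of the proposition. At $x=2+N^\varepsilon\eta$ we have $r=0$, and the probability is increasing in $x$. For $x\le2-N^\varepsilon\eta$, use $\lambda_j(H^\circ+V)\ge\lambda_{j+n_0}(H)$ and (1.2). Outside the window we take $\widetilde\psi$ constant.

Let $A_L$ be (2.4) with $(1-\mathcal EU)^{-1}$ replaced by $\sum_{l\le L}(\mathcal EU)^l$. It is a polynomial in the entries. On (2.3), $\|A-A_L\|\le N^{-L/6}$ and $\|A_L\|\le1$.

**Step 2: Fourier decay.** We claim that for self-adjoint $K$,
$$\big|\mathbb Ee^{i\operatorname{Tr}KA_L}\big|\le e^{-L}\qquad\text{if }N\theta\le\|K\|_2\le N^{D+4}.\tag{2.5}$$

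Write $\|K\|_2=N\theta q$, and put $k=\lfloor2\log_Nq\rfloor\le2D+8$ and $\widetilde K=QKQ^*$. Let $J\subset I^c$ index the $\lceil N^{k+1}/(2q^2)\rceil$ columns of $\widetilde K$ of largest norm. With $\rho=(|J|/N)^{1/2}$,
$$\rho N^{-1-k/2}\|K\|_2\asymp\theta,\qquad\sum_{b\in J}\sum_{a\ne b}|\widetilde K_{ab}|^2\ge\tfrac12\rho^2\|K\|_2^2.\tag{2.6}$$
The second bound uses $\|\widetilde K\|_2=\|K\|_2$ and $|\widetilde K_{bb}|\lesssim\|K\|_2/N$.

Choose $\lfloor(m-n_0)/(k+1)\rfloor$ vertex-disjoint paths $\pi=(i_0,\dots,i_k)$ in $I\setminus I_0$. Form $k+1$ groups of variables:

- group $0$ consists of the entries $X_{bi_0}$, for all $b\in J$ and all paths;
- group $g$, for $1\le g\le k$, consists of the entries $B_{i_{g-1}i_g}$, for all paths.

Let $\Delta_g$ replace group $g$ by an independent copy and subtract the original value. Applying Cauchy–Schwarz $k+1$ times gives
$$\big|\mathbb Ee^{i\operatorname{Tr}KA_L}\big|^{2^{k+1}}\le\mathbb Ee^{i\Delta_0\cdots\Delta_k\operatorname{Tr}KA_L}.\tag{2.7}$$

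Resampling group $0$ changes $Z$ by $\delta Z$ and $\mathcal E$ by $\delta_0$. Resampling group $g\ge1$ changes only $\mathcal E$, by $\delta_g$. These changes add. The entries of $\delta_0$ are centered quadratic forms whose coefficients have squared sum at most $C\sum_{b\in J}(R^2)_{bb}\lesssim\rho^2N^{4/3}$. Hence, outside an event of probability $e^{-L^3}$,
$$\max_i\|(\delta Z)_i\|\lesssim\rho N^{-1/2},\quad\|\delta_0\|\lesssim\rho mN^{-1/3},\quad\|\delta_g\|\lesssim N^{-1/2}\ \ (g\ge1).\tag{2.8}$$
The last bound holds because $\delta_g$ is supported on a matching.

With $Z_\omega=Z+\omega_0\delta Z$ and $\mathcal E_\omega=\mathcal E+\sum_g\omega_g\delta_g$,
$$\Delta_0\cdots\Delta_k\operatorname{Tr}KA_L=\int_{[0,1]^{k+1}}\partial_{\omega_0}\cdots\partial_{\omega_k}\sum_{l\le L}\operatorname{Tr}\big(KZ_\omega U(\mathcal E_\omega U)^lZ_\omega^*\big)\,d\omega.$$
The terms with $l<k$ vanish. In the term $l=k$, the derivative $\partial_{\omega_0}$ must act on $Z_\omega$ or $Z_\omega^*$. Now $\delta Z$ is supported on the columns $i_0$, and $U$ is the identity on the paths. So the factors $\delta_g$ must follow a path in order. This term therefore equals $\sum_\pi\ell_\pi$, where
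$$\ell_\pi=2\operatorname{Re}\Big[(Z+\tfrac12\delta Z)_{i_k}^*K(\delta Z)_{i_0}\prod_{g=1}^k(\delta_g)_{i_{g-1}i_g}\Big].$$

Let $\mathcal R$ be the sum of the terms with $l>k$. Each contains an extra factor $\mathcal E_\omega$ or $\delta_0$. On (2.3) and (2.8), we get from (2.6) that
$$|\ell_\pi|\lesssim\theta,\qquad|\mathcal R|\lesssim\theta m^2N^{-1/3},\qquad\text{so that }|\mathcal R|\le N^{-1/12}.$$

The $\ell_\pi$ depend on disjoint sets of variables. They are symmetric, since exchanging group $0$ with its copy reverses their signs. By orthogonality of the monomials in distinct centered entries, and (A3) when $\beta=2$,
$$\mathbb E\ell_\pi^2\ge cN^{-k-2}\sum_{b\in J}\sum_{a\ne b}|\widetilde K_{ab}|^2\ge c'\theta^2.$$
This includes $k=0$, where $\ell_\pi=\Delta_0(X_{i_0}^*\widetilde KX_{i_0})$. Since also $\mathbb E\ell_\pi^4\lesssim\theta^4$,
$$0\le\mathbb Ee^{i\ell_\pi}=\mathbb E\cos\ell_\pi\le1-c\theta^2.\tag{2.9}$$

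The remainder $\mathcal R$ is a polynomial of degree $O(L)$ in variables bounded by $1$. The absolute values of its coefficients sum to at most $N^{CL}$. Replacing $e^{i\mathcal R}$ by its Taylor polynomial of degree $L-1$ changes the right side of (2.7) by at most
$$\mathbb E|\mathcal R|^L\le N^{-L/12}+N^{CL^2}e^{-L^3}.$$
Each monomial in this Taylor polynomial involves the variables of only $O(L^2)$ paths. Every other path contributes a factor (2.9). The expectation that remains is thus at most
$$N^{CL^2}e^{-cm\theta^2}\le N^{CL^2}e^{-cN^{1/40}}.$$
So the right side of (2.7) is at most $2N^{-L/12}$, which proves (2.5).

**Step 3: construction of $\widetilde\psi$.** Let $n\le N^{8\varepsilon}$ be the real dimension of the space of self-adjoint $r\times r$ matrices. (If $r=0$, take $f_2=1$ below.) Let $f_0$ be the indicator of the matrices with norm at most $2$ and fewer than $j$ positive eigenvalues. Let $f_1$ be its convolution with an isotropic Gaussian of standard deviation $h=N^{-D-3}$. The number of positive eigenvalues is monotone in the matrix. So on (2.3),
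$$f_1(A_L+Nh)-e^{-N}\le f_0(A)\le f_1(A_L-Nh)+e^{-N}.\tag{2.10}$$

Consider the de la Vallée Poussin kernel whose Fourier transform is $1$ on $[-N\theta,N\theta]$, vanishes outside $2n+1$ times this interval, and is linear in between. Its $L^1$ norm is at most $1+1/n$. Let $f_2$ be the convolution of $f_1$ with this kernel in each of $n$ orthonormal coordinates. Then $|f_2|\le e$, and Bernstein's inequality gives
$$\|f_2^{(l)}\|\le e\,(3n^{3/2}N\theta)^l.\tag{2.11}$$

The Fourier transform of $f_1-f_2$ vanishes for $\|K\|_2\le N\theta$, and it is bounded by $N^ne^{-h^2\|K\|_2^2/2}$. By Fourier inversion and (2.5),
$$|\mathbb E(f_1-f_2)(A_L\pm Nh)|\le N^{Cn}(e^{-L}+e^{-N}),$$
which is smaller than any power of $N$. By (2.11), $f_2$ is $N$-Lipschitz. So (2.10) shows that the conditional probability we want equals
$$\mathbb E\big[\mathbf 1_{(2.3)}f_2(A(W))\big]+O(N^{-D-1}).$$
Define $\widetilde\psi$ by integrating this expectation over the $H'$ satisfying (2.1).

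Neither $f_2$ nor the event (2.3) depends on $W$. The $l$-th derivative of $A$ in directions $Y_1,\dots,Y_l$ is the sum, over all orderings, of
$$Z(1-U\mathcal E)^{-1}Y_1\mathcal E'Y_2\cdots\mathcal E'Y_l(1-\mathcal EU)^{-1}Z^*,\qquad\mathcal E'=(1-\mathcal EU)^{-1}\mathcal E.$$
By (2.3), the columns of $Z(1-U\mathcal E)^{-1}$ have norm $\lesssim N^{-1/2}$. The $Y_i$ are supported on $I_0\times I_0$, so $\|A^{(l)}\|\lesssim C_lN^{-1-(l-1)/5}$. The chain rule and (2.11) give
$$\|\widetilde\psi^{(k)}\|\le C_k(N^{C\varepsilon}\theta)^k\le C_kN^{-k/25}.\qquad\square$$

## 3. The loop equation and its solution

### 3.1 Derivatives indexed by graphs

Fix a large $D$. With $G$ independent of $H$, let
$$H_t=\sqrt t\,H+\sqrt{1-t}\,G,\qquad0\le t\le t_*=1-N^{-2D-4}.$$
These matrices satisfy (A1)–(A3) uniformly in $t$. In this section $S,T,\Theta$ refer to $H_t$. Put
$$\phi(x,V)=\mathbb P(\lambda_j(H_t+V)\le x),\qquad\psi(x,W)=\phi(x,V(W)),$$
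$$\xi=x-2,\qquad s=N^{2/3}\xi,\qquad d=-N^{-1}\partial_x,\qquad y=\alpha d.$$
Because of the Gaussian component, $\phi$ is smooth, with $k$-th derivatives bounded by $C_kN^{Ck}$. When it is regarded as a function of $x$ alone, $\phi$ means $\phi(x,0)$.

Define constant vector fields $\partial_{ab}$ by $\partial_{ab}V_{ef}=\delta_{eb}\delta_{af}+\sigma\delta_{ea}\delta_{bf}$, and let $\nabla_{ab}$ be the same fields in the variable $W$. Then
$$\partial_{ab}U_{ef}=U_{eb}U_{af}+\sigma U_{ea}U_{bf},\qquad\partial=U\nabla U.\tag{3.1}$$
In all products of $U$, $W$ and $\nabla$, the derivatives act only on $\psi$.

A *graph* $\Gamma$ is a finite multiset of edges $ab$ on the labels $1,\dots,N$, with loops allowed. Edges are directed if $\beta=2$. Write $|\Gamma|$ for the number of edges, and
$$[\Gamma]=\Big(\prod_{ab\in\Gamma}\nabla_{ab}\Big)\psi(x,0).$$
Each derivative of $\phi$ at $V=0$ is an integer combination of boundedly many $[\Gamma]$.

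Shifting $x$ is the same as adding a multiple of the identity to $V$, so
$$y\psi=N^{-1}\operatorname{Tr}(U\nabla U)\psi.\tag{3.2}$$
Thus $y[\Gamma]$ equals $N^{-1}\sum_a[\Gamma\cup\{aa\}]$, plus $N^{-1}$ times boundedly many terms $[\Gamma']$ with $|\Gamma'|\ge\max(1,|\Gamma|-1)$.

**Lemma 5.** For fixed $i,k,|\Gamma|$ with $k+|\Gamma|\ge1$, and for $x$ in a fixed bounded interval,
$$|s^id^k[\Gamma]|\le CN^{-(k+|\Gamma|)/30}.$$
This also holds if one entry of $H$ is frozen at a value of modulus at most $N^{-2/5}$.

*Proof.* Let $I_0$ contain the vertices of $\Gamma$ and the indices of the frozen entry. Apply Proposition 4 to $H_t$, conditionally on its $I_0\times I_0$ block, and average over that block.

Approximate $[\Gamma]$ by a difference quotient with step $N^{-D'}$. The crude derivative bounds make the error as small a power of $N$ as we wish. Then choose the accuracy in Proposition 4 much finer than $N^{-D'|\Gamma|}$. This shows that $[\Gamma]$ agrees with the corresponding derivative of $\widetilde\psi$ to any prescribed polynomial accuracy.

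Hence $|[\Gamma]|\le CN^{-|\Gamma|/25}$, and for $|s|\ge N^\varepsilon$ and $\Gamma\ne\emptyset$ it is smaller than any power of $N$. This proves the case $k=0$. The general case follows by induction from (3.2). $\square$

Call a function $e(x)$ *negligible* if $\sup_{|\xi|\le1}|s^id^ke|\le C_{ik}N^{-D}$ for all $i,k\ge0$. **From now on, identities hold up to negligible functions.** Since $D$ is arbitrary, the loss of a fixed power of $N$ is harmless.

A *bounded combination* is a linear combination in which the sum of the absolute values of the coefficients, all exponents, and all numbers of edges are bounded uniformly in $N$, $t$ and the labels. Let $\mathcal M$ be the class of bounded combinations of the functions $\xi^i[\Gamma]$ with $\Gamma\ne\emptyset$, and let
$$\mathcal J=\xi\mathcal M+N^{-1/2}\mathcal M.$$
We write $\equiv$ for equality modulo $\mathcal J$. Lemma 5 has two consequences that we use repeatedly.

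- Graphs with sufficiently many edges are negligible. We may therefore use downward induction on $|\Gamma|$.
- Let $\mathcal X,\mathcal Y\subset\mathcal M$ be closed under bounded combinations and multiplication by $\xi$. Finitely many substitutions show that
$$\mathcal X\subset\mathcal Y+\xi\mathcal X+N^{-1/2}\mathcal X\quad\Longrightarrow\quad\mathcal X\subset\mathcal Y.\tag{3.3}$$

### 3.2 The equation

The indicator $\iota(Y)=\mathbf 1\{\lambda_j(Y)\le0\}$ is invariant under $Y\mapsto gYg^*$ for every invertible $g$. Differentiating at $g=1$ gives $\sum_kY_{ak}\partial_{kb}\iota=0$ in the sense of distributions. By Gaussian integration by parts, the smooth function $f(Y)=\mathbb E\iota(Y+\sqrt{1-t}\,G)$ satisfies
$$\sum_k\Big(Y_{ak}+\frac{1-t}N\partial_{ak}\Big)\partial_{kb}f=0.$$

Put $Y=\sqrt tH+V-x$, take expectations, and apply the cumulant expansion [HK, Lemmas 3.1 and 7.1] to $H_{ak}$. This gives
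$$\sum_k(x-V)_{ak}\partial_{kb}\phi=\sum_k(S_{ak}\partial_{ak}+\mathcal K_{ak})\partial_{kb}\phi.\tag{3.4}$$
Here $\mathcal K_{ak}$ is a finite sum, over $n\ge3$, of homogeneous polynomials of degree $n-1$ in $\partial_{ak},\partial_{ka}$ with coefficients $O(N^{-n/2})$. For $k=a$ it also contains a term $O(N^{-1})\partial_{aa}$.

We use (3.4) only through finitely many derivatives at $V=0$. If the expansion is stopped at order $n$, the remainder for one entry is at most $CN^{-(n+1)/2}$ times a derivative of $\phi$ with that entry frozen in $|H_{ak}|\le N^{-2/5}$, plus a tail term smaller than any power of $N$. By Lemma 5, the total remainder is negligible for large $n$.

Insert (3.1) and $x-V=1+\xi+U^{-1}$ into (3.4). Multiply on the right by $U^{-1}$, and cancel $(U\nabla)_{ab}$ using $\sum_kS_{ak}=1$. The result is
$$\big(\nabla_{ab}+\xi(U\nabla)_{ab}\big)\psi=\sum_kS_{ak}\mathcal D_{akb}\psi+(\mathcal K\text{-terms}),\tag{3.5}$$
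where
$$\begin{aligned}\mathcal D_{akb}={}&W_{kk}(U\nabla)_{ab}+\delta_{ab}(U\nabla U)_{kk}+\sigma U_{ka}(U\nabla)_{kb}\\&+\sigma\delta_{kb}(U\nabla U)_{ka}+(U\nabla U)_{ak}(U\nabla)_{kb}.\end{aligned}$$

Call a graph *balanced* if all degrees are even ($\beta=1$), or if in-degree equals out-degree at each vertex ($\beta=2$). Let $\mathcal O\subset\mathcal M$ be the class generated by the unbalanced graphs. Passing between $\partial$ and $\nabla$ preserves the parity of each degree, because the change of variables commutes with conjugation by diagonal sign matrices.

Let $\Gamma=\Gamma_0\cup\{ab\}$, and apply the derivatives of $\Gamma_0$ to (3.5) at $W=0$. Call $k$ *fresh* if it is not a vertex of $\Gamma$. For fresh $k$ we may set row and column $k$ of $W$ to zero, so that
$$\mathcal D_{akb}=\delta_{ab}\nabla_{kk}+(U\nabla)_{ak}\nabla_{kb}.$$
The terms with $k$ not fresh lie in $N^{-1}\mathcal M$. In the third-cumulant terms, a fresh $k$ has odd degree. All other $\mathcal K$-terms lie in $N^{-1}\mathcal M$. Therefore
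$$[\Gamma]\in\sum_{k\text{ fresh}}S_{ak}\Big([\Gamma_k^+]+\sum_h[\Gamma_{h,k}]\Big)-\xi\Big([\Gamma]+\sum_{h\in\Gamma_0}[\Gamma/h]\Big)+N^{-1/2}\mathcal O+N^{-1}\mathcal M.\tag{3.6}$$
Here $h$ runs over the half-edges at $a$ other than the initial half of $ab$, and only over incoming ones if $\beta=2$. The graphs are defined as follows.

- $\Gamma_k^+$ replaces $ab$ by the two edges $ak,kb$.
- $\Gamma_{h,k}$ detaches $h$ and the initial half of $ab$ from $a$, and attaches both to $k$.
- $\Gamma/h$ replaces the edge $ea$ containing $h$, together with $ab$, by the single edge $eb$.

### 3.3 Reduction to derivatives in $x$

**Lemma 6.**

(a) $\mathcal O\subset N^{-1}\mathcal M$.

(b) If $\Gamma'$ is an injective relabelling of $\Gamma$, then $[\Gamma]-[\Gamma']\in N^{-1}\mathcal M$.

(c) $[\Gamma]\equiv y^n\phi$ if $\Gamma$ consists of $n$ loops, and $[\Gamma]\equiv0$ otherwise. That is, modulo $\mathcal J$, the Taylor series of $\psi$ is $e^{d\operatorname{Tr}W}\phi$.

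(d) Every element of $\mathcal M$ is a bounded combination of the functions $\xi^id^k\phi$ with $k\ge1$.

*Proof.* (a) Apply (3.6) at a vertex $a$ of odd degree ($\beta=1$), or with out-degree larger than in-degree ($\beta=2$). All the displayed graphs remain unbalanced at $a$. The graph $\Gamma_k^+$ has more edges, and $\Gamma_{h,k}$ has the same number of edges and smaller degree at $a$. Induction gives $\mathcal O\subset N^{-1}\mathcal M+\xi\mathcal O+N^{-1/2}\mathcal O$. Now use (3.3).

(b) Let $\mathcal Z$ be generated by the differences in question, and put $\mathcal Z'=\xi\mathcal Z+N^{-1}\mathcal M$. By (3.3), it suffices to show that $[\Gamma]$ is independent of the labels modulo $\mathcal Z'$. By (a) we may assume that $\Gamma$ is balanced. We use downward induction on the number of edges and, for a fixed number of edges, on the number of vertices.

If some vertex has degree at least $4$, apply (3.6) there. The graph $\Gamma_k^+$ has more edges, and $\Gamma_{h,k}$ has more vertices. Since $\sum_{k\text{ fresh}}S_{ak}=1+O(1/N)$, the claim follows.

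Otherwise all degrees are $2$. Fix all labels except $a$, and write $f_a=[\Gamma]$. Set $f_a=0$ for the $O(1)$ values of $a$ already used. There is exactly one $h$, and $[\Gamma_{h,k}]=f_k$. So (3.6) and induction give
$$((1-S)f)_a=g+e_a,$$
where $g$ does not depend on $a$, $e_a\in\mathcal Z'$ for the allowed $a$, and $e_a\in\mathcal M$ for the others. Since $(1+\Theta)(1-S)=1-\Pi$,
$$f_a-(\Pi f)_a=g+e_a+\sum_k\Theta_{ak}e_k.$$
By (1.1), $f_a-f_{a'}\in\mathcal Z'$ for allowed $a,a'$. Change the labels one at a time.

(c) By (a) and (b), equation (3.6) becomes $[\Gamma]\equiv[\Gamma_k^+]+\sum_h[\Gamma_{h,k}]$ for any fresh $k$. If $a$ has degree $2$, this says $[\Gamma_k^+]\equiv0$. So a disjoint union of cycles is $\equiv0$ unless all its cycles are loops. For $n$ loops at distinct vertices, (3.2) and (b) give $[\Gamma]\equiv y^n\phi$.

For the other balanced graphs, expand at a vertex of degree at least $4$ and use the induction from (b). Every resulting graph contains an edge that is not a loop, with one exception: $\Gamma$ consists of loops and $h$ is the other half of $ab$. In that case the term again consists of $|\Gamma|$ loops.

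(d) This follows from (c) and (3.3). $\square$

To identify $\gamma$ and $v$, we need the two-cycle to the next order. Consider functions of distinct labels $a_1,\dots,a_n$ with values in $\mathcal J$. Write $f\simeq f'$ if
$$f-f'\in\sum_ig_i(a_i)+N^{-1}\mathcal J$$
for some functions $g_i$ with values in $\mathcal J$. Extend these functions to coinciding labels by any values in $\mathcal J$. Applying $S$, $\Pi$ or $\Theta$ in one label preserves $\simeq$, since coinciding labels contribute only $N^{-1}\mathcal J$.

**Lemma 7.** For $a\ne b$,
$$[ab,ba]\simeq\sum_{l\ge1}(T^l)_{ab}\big(2(l+1)\sigma y+(l+1)^2y^2\big)\phi.$$

*Proof.* For $n\ge2$ let $X_n=[a_1a_2,a_2a_3,\dots,a_na_1]$. It lies in $\mathcal J$ by Lemma 6(c). Apply (3.5) with $ab=a_1a_2$.

By Lemma 6(a) and (b), the $\xi$-terms and the $\mathcal K$-terms are $\simeq0$. In particular, the fourth cumulants and the diagonal correction contribute a function of $a_1$ alone, modulo $N^{-1}\mathcal J$.

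In the terms with $k$ not fresh, Lemma 6(c) lets us replace $\nabla$ by $y$ times the identity. Since $a\ne b$, the operator $\mathcal D_{akb}$ becomes
$$yW_{kk}U_{ab}+\sigma yU_{ka}U_{kb}+\sigma y\delta_{kb}(U^2)_{ka}+y^2(U^2)_{ak}U_{kb}.$$
The remaining derivatives extract the coefficient of $W_{a_1a_n}W_{a_na_{n-1}}\cdots W_{a_3a_2}$, which means $W_{a_1a_2}$ when $n=2$. With $1-S$ acting on the label $a_1$, we obtain
$$(1-S)X_n\simeq\sum_kS_{a_1k}X_{n+1}(a_1,k,a_2,\dots,a_n)+b_n\phi,\tag{3.7}$$
where $b_n=0$ for $n\ge5$ and
$$b_2=(3\sigma y+2y^2)T_{a_1a_2},\quad b_3=(\sigma y+y^2)T_{a_1a_2}+(\sigma y+2y^2)T_{a_1a_3},\quad b_4=y^2T_{a_1a_3}.$$

Equation (3.7) determines $X_n$ from $X_{n+1}$, up to $\simeq$. Indeed, suppose that $f$ is cyclically symmetric and $(1-S)f\simeq0$. Applying $1+\Theta$ shows that $f$ is $\simeq$ its average over $a_1$. By symmetry the same holds for each label. So $f$ is $\simeq$ a constant, and $f\simeq0$.

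Downward induction now gives $X_n\simeq0$ for $n\ge5$, and then
$$X_4\simeq y^2(\Theta_{a_1a_3}+\Theta_{a_2a_4})\phi,\quad X_3\simeq(P_{a_1a_2}+P_{a_2a_3}+P_{a_3a_1})\phi,\quad X_2\simeq P'_{a_1a_2}\phi,$$
where
$$P=\sigma y\Theta+y^2(2\Theta+\Theta^2),\qquad P'=\sigma y(4\Theta+2\Theta^2)+y^2(4\Theta+5\Theta^2+2\Theta^3).$$
These functions solve (3.7) because $(1-T)\Theta=T$ and
$$(1-T)P=y^2\Theta+(\sigma y+y^2)T=y^2T\Theta+(\sigma y+2y^2)T,$$
$$(1-T)P'=(1+T)P+(3\sigma y+2y^2)T.$$
Expanding $P'$ in powers of $T$ gives the lemma. $\square$

## 4. Comparison with the Gaussian ensemble

Now $S$ and $T$ refer to $H$ again, so the profile of $H_t$ is $\Pi+tT$. Let $\Phi_N(x)=\mathbb P(\lambda_j(G)\le x)$.

**Proposition 8.** For every $D$ and all sufficiently large $n_1$, uniformly for $|\xi|\le1/2$,
$$\mathbb P(\lambda_j(H)\le x)=\Big(\sum_{n\le n_1}\frac{(\gamma d+\frac v2d^2)^n}{n!}+\xi\mathcal P'+N^{-1/2}\mathcal P''\Big)\Phi_N(x)+O(N^{-D}),$$
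where $\mathcal P'$ and $\mathcal P''$ are bounded combinations of the operators $\xi^id^k$ with $k\ge1$.

*Proof.* Put $\tau_a=\mathbb EH_{aa}^2-\alpha S_{aa}$. The cumulant expansion, with remainders bounded as after (3.4), gives
$$\partial_t\phi=\frac1{2\alpha}\sum_{a,b}T_{ab}\partial_{ab}\partial_{ba}\phi+\frac1{2\alpha^2}\sum_a\tau_a\partial_{aa}^2\phi+\sum_{n\ge3}\frac n2t^{n/2-1}\sum_{a\le b}\mathcal C_{ab}^n\phi.\tag{4.1}$$
The sum over $n$ is finite. The operator $\mathcal C^n_{ab}$ differentiates in the entry $V_{ab}$ and its conjugate. Its symbol is the degree $n$ part of the formal cumulant generating function of $H_{ab}$, so its coefficients are $O(N^{-n/2})$. We evaluate the terms modulo $\mathcal J$.

*The variance profile.* By (3.1),
$$\partial_{ab}\partial_{ba}\phi=[ab,ba]+[aa]+[bb]+2\sigma\delta_{ab}[aa].$$
The row sums of $T$ vanish. Hence $[aa]+[bb]$ contributes nothing, and $f\simeq0$ implies $\sum_{a\ne b}T_{ab}f(a,b)\in\mathcal J$. Use Lemma 7, with $tT$ in place of $T$, for $a\ne b$. Use Lemma 6(c) for $a=b$. The first term of (4.1) is then
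$$\equiv\sum_{l\ge1}t^{l-1}\operatorname{Tr}(T^l)\Big(l\sigma d+\frac\alpha2l^2d^2\Big)\phi.$$

*The diagonal variances.* By Lemma 6(c), we may replace $\phi(x,V)$ by $e^{d\operatorname{Tr}W}\phi$, where $\operatorname{Tr}W=\sum_{n\ge1}\operatorname{Tr}V^n$. If the only nonzero entry of $V$ is $V_{aa}=h$, then $\operatorname{Tr}W=h+h^2+\cdots$. So the second term of (4.1) is $\equiv\tau(d+\frac12d^2)\phi$.

*The fourth cumulants.* If the only nonzero entries of $V$ are $V_{ab}=\overline{V_{ba}}=h$, with $a\ne b$, then $\operatorname{Tr}W=2|h|^2+2|h|^4+\cdots$. The coefficient of $|h|^4$ in $e^{d\operatorname{Tr}W}$ is $2d+2d^2$. So the terms with $n=4$ and $a<b$ are $\equiv2t\kappa(d+d^2)\phi$.

*The remaining terms.* Those with $n=3$ and $a<b$ lie in $N^{1/2}\mathcal O\subset N^{-1/2}\mathcal M$. Those with $n\ge5$, or with $n\ge3$ and $a=b$, lie in $N^{-1/2}\mathcal M$ by counting.

By Lemma 6(d), we obtain a closed equation $\partial_t\phi=\mathcal A_t\phi$, where $\mathcal A_t$ is a bounded combination of the $\xi^id^k$ with $k\ge1$. We may take its coefficients real. They are produced by finitely many algebraic steps from the cumulants of $H_t$, so they are continuous on $0\le t\le1$ and independent of $j$. Modulo multiples of $\xi$ and $N^{-1/2}$, the $\mathcal A_t$ commute and
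$$\int_0^1\mathcal A_t\,dt=\gamma d+\tfrac v2d^2.$$

Solve the equation by Picard iteration on $[0,t_*]$. Since $d\xi=\xi d-N^{-1}$, a product of $n$ operators $\mathcal A_t$ is a bounded combination of terms $N^{-l}\xi^id^k$ with $k\ge1$ and $k+l\ge n$. By Lemma 5, it maps $\phi$ to $O(N^{-n/30})$ at every time. Negligible functions stay negligible under such products. So finitely many iterations give the stated formula for $H_{t_*}$. Extending the time integrals to $1$ changes it by $O(N^{-D})$.

Finally, $\|H-H_{t_*}\|=O(N^{-D-2})$ with overwhelming probability, and $|\partial_x\phi|\le N$. So the formula also holds for $H$. $\square$

## 5. The Gaussian ensembles: proof of Theorem 3

We derive a recursion in $N$. Deleting the first row and column corresponds to $V_{11}\to-\infty$, that is, to $W_{11}\to-1$. Proposition 4 controls the Taylor series of $\psi$ all the way to this point.

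**Step 1: the invariant loop equation.** For $H=G$, equation (3.5) is exact, with $S=\Pi$ and no $\mathcal K$-terms. The function $\psi$ is invariant under conjugation of $W$. So its Taylor polynomial $\Psi$ of a large fixed degree is a polynomial in the traces $p_n=\operatorname{Tr}W^n$. Its coefficients of degree $k$ in $W$ are bounded combinations of $[\Gamma]$ with $|\Gamma|=k$. By Lemma 5, $\Psi$ satisfies (3.2) and (3.5) up to polynomials with negligible coefficients.

Put
$$\mathsf c_n=\alpha n\frac{\partial}{\partial p_n},\qquad\mathsf c(w)=\sum_{n\ge1}w^{n-1}\mathsf c_n,\qquad u=1+w,\qquad\hat p_l=p_l+2p_{l+1}+p_{l+2},$$
with the convention $p_0=0$. Then $\nabla\Psi=\mathsf c(W)\Psi$ and $\operatorname{Tr}(U^2W^l)=N\delta_{l0}+\hat p_l$. For the second derivatives in (3.5), differentiating the power $W^q$ gives
$$\sum_{e,k}(U^2)_{ek}\nabla_{ae}\big((W^q)_{kb}\big)=\sum_{l+m=q-1}\big(\operatorname{Tr}(U^2W^l)W^m+\sigma U^2W^{q-1}\big)_{ab}.$$

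For large $N$, the matrices $W^i\prod p_n$ of bounded degree are linearly independent. We may therefore replace $W$ by a scalar $w$. Equations (3.2) and (3.5) become the following relations, both acting on $\Psi$:
$$\mathsf c_1=y-N^{-1}\sum_{l\ge0}\hat p_l\mathsf c_{l+1},\tag{5.1}$$
$$\begin{aligned}\sum_{n\ge2}w^{n-2}\mathsf c_n=\xi u\,\mathsf c(w)-\frac1N\Big\{&(p_1u+2\sigma u^2)\mathsf c(w)+\sigma u^3\mathsf c'(w)+u^3\mathsf c(w)^2\\&+\sum_{l\ge0}\hat p_l\Big(\mathsf c_{l+1}+u\sum_{m\ge0}w^m\mathsf c_{l+m+2}\Big)\Big\}.\end{aligned}\tag{5.2}$$

Substitute these relations repeatedly. Each substitution either removes a factor $\mathsf c_n$ or gains a factor $\xi$ or $N^{-1}$. So each $\mathsf c_n\Psi$ is a finite combination of terms $N^{-l}\xi^id^k\Psi$ with coefficients in $\mathbb Q[p_1,p_2,\dots]$, where
$$k\ge1,\qquad\text{and }k=1\text{ whenever }l=0.\tag{5.3}$$

Give such a term the *weight* $3l+2i+k$. Modulo weight at least $6$, we may replace $\mathsf c_n$ by $\delta_{n1}y$ in all the $N^{-1}$ terms of (5.1) and (5.2). This gives $\mathsf c_n=0$ for $n\ge6$, and
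$$\begin{aligned}\mathsf c_1&=y-N^{-1}(2p_1+p_2)y,\\\mathsf c_2&=\xi y-N^{-1}\big((2\sigma+3p_1+p_2)y+y^2\big),\\\mathsf c_3&=\xi y+\xi^2y-N^{-1}\big((4\sigma+p_1)y+3y^2\big),\\\mathsf c_4&=2\xi^2y-N^{-1}(2\sigma y+3y^2),\\\mathsf c_5&=\xi^2y-N^{-1}y^2.\end{aligned}$$

**Step 2: removing one row.** For $0\le\vartheta\le1$, let $\Psi_\vartheta$ be $\Psi$ evaluated at $p_n=(-1)^n\vartheta$. Then $\partial_\vartheta\Psi_\vartheta=\sum_n\frac{(-1)^n}{\alpha n}\mathsf c_n\Psi$, so
$$\partial_\vartheta\Psi_\vartheta=\Big(-d+\frac{\xi d}6-\frac{\xi^2d}{30}-\frac{\sigma+2\vartheta}{6N}d-\frac\alpha{20N}d^2+\text{terms of weight}\ge6\Big)\Psi_\vartheta.\tag{5.4}$$

We have $\Psi_0=\Phi_N$. The function $\Psi_1$ is the Taylor polynomial evaluated at the matrix $W$ whose only nonzero entry is $W_{11}=-1$. Apply Taylor's theorem to $\widetilde\psi$, and compare derivatives as in Lemma 5. This shows that $\Psi_1$ approximates the distribution function of $\lambda_j$ for the minor of $G$, to any prescribed polynomial accuracy once the degree of $\Psi$ is large.

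The difference of these two functions has bounded $d$-derivatives of every order. It is also smaller than any power of $N$ for $|s|\ge N^\varepsilon$. By the interpolation inequality for derivatives, it is negligible.

Put $\nu=1-\vartheta/N$ and
$$f_\vartheta(s)=\Psi_\vartheta\big(2\nu^{1/2}+sN^{-2/3}\nu^{-1/6}\big),\qquad|s|\le\sqrt N.$$
Then $f_0=F_N$ and $f_1=F_{N-1}$. The change of variables adds to the operator in (5.4) the term
$$\Big(\nu^{-1/2}-\frac{x-2\nu^{1/2}}{6\nu}\Big)d=\Big(1-\frac\xi6+\frac\vartheta{3N}\Big)d+\text{terms of weight}\ge6.$$
What remains is $-\frac\sigma{6N}d-\frac1{30}\xi^2d-\frac\alpha{20N}d^2$, plus terms of weight at least $6$.

In the variable $s$, a term of weight $q+3$ carries the factor $N^{-1-q/3}$. By (5.3) it has order at most $q$. Expand $\nu$ in powers of $1/N$ and apply Picard iteration in $\vartheta$. We get a finite sum
$$F_{N-1}=\mathcal T(N)F_N,\qquad\mathcal T(N)=1+\sum_{q\ge1}N^{-1-q/3}\mathcal B_q.\tag{5.5}$$
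Each $\mathcal B_q$ is a combination of $\partial_s,\dots,\partial_s^q$ over $\mathbb Q[s]$, and
$$\mathcal B_1=\frac\sigma6\partial_s,\qquad\mathcal B_2=\frac{s^2}{30}\partial_s-\frac\alpha{20}\partial_s^2.$$
The truncations here and below are justified by Lemma 5, which gives
$$|N^{-q/3}s^i\partial_s^kf_\vartheta|\le CN^{-q/30}\qquad(1\le k\le q).\tag{5.6}$$

**Step 3: summation over $N$.** Consider formal series $\mathcal Q(N)=1+\sum_{q\ge1}N^{-q/3}\mathcal Q_q$, where $\mathcal Q_q$ is a combination of $\partial_s,\dots,\partial_s^q$ over $\mathbb Q[s]$. They form a group. Exactly one of them satisfies $\mathcal Q(N-1)=\mathcal T(N)\mathcal Q(N)$, because the coefficient of $N^{-1-q/3}$ expresses $\frac q3\mathcal Q_q$ through earlier terms. In particular,
$$\mathcal Q_1=3\mathcal B_1,\qquad\mathcal Q_2=\tfrac32(\mathcal B_2+\mathcal B_1\mathcal Q_1).$$
These are the operators stated in Theorem 3.

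Let $g_N$ be a sufficiently long truncation of $\mathcal Q(N)^{-1}$ applied to $F_N$. By (5.5) and (5.6), on $|s|\le\sqrt N$,
$$|s^i\partial_s^k(g_{N-1}-g_N)|\le CN^{-D+k/3},\qquad|g_N-F_N|\le CN^{-1/30}.$$
Since $F_N\to F$ weakly, summing over dimensions gives
$$|s^i\partial_s^k(g_N-F)|\le CN^{-D+1+k/3}\qquad(|s|\le\sqrt N,\ k\le3D-6).\tag{5.7}$$
As $D$ is arbitrary, $F$ is smooth. Taking $N=\lceil s^2\rceil$ and using the weighted bounds (5.6) shows that its derivatives decay faster than any power of $|s|$.

Apply to $g_N$ the truncation of $\mathcal Q(N)$ at order $M'$. By (5.6), the result is $F_N+O(N^{-M'/30})$, and each derivative of the error costs at most $N^{1/3}$. Choose $M'$ large in terms of $M$ and the number of derivatives wanted. Then choose $D$ large in terms of $M'$. By (5.7) we may replace $g_N$ by $F$. The terms with $M<q\le M'$ are then $O(N^{-(M+1)/3})$.

This proves Theorem 3 on $|s|\le\sqrt N$. For larger $|s|$, both sides are within any power of $N$ of $\mathbf 1_{s>0}$. $\square$

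## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Insert Theorem 3 into Proposition 8, using $d=-N^{-1/3}\partial_s$ and $\xi=N^{-2/3}s$. To any prescribed polynomial accuracy, $\mathbb P(N^{2/3}(\lambda_j(H)-2)\le s)$ equals
$$\Big(1-\frac{\gamma\,\partial_s}{N^{1/3}}+\frac{(\gamma^2+v)\partial_s^2}{2N^{2/3}}+\cdots\Big)\Big(1+\frac{\sigma\,\partial_s}{2N^{1/3}}+\frac{\mathcal Q_2}{N^{2/3}}+\cdots\Big)F(s).$$
The dots stand for finitely many terms, each equal to $N^{-q/6}$, with $q\ge5$, times a differential operator with bounded polynomial coefficients and no zeroth-order term. For $|s|>\sqrt N$ the same statement follows from (1.2) and the decay of the derivatives of $F$.

Replace $s$ by $s+(\gamma-\sigma/2)N^{-1/3}$ and use Taylor's formula. The $N^{-1/3}$ term cancels, and the $N^{-2/3}$ term is $\mathcal L_4F$. This proves the expansion.

In the permutation invariant case with fixed entry laws, $T=0$ and $[\Gamma]$ does not depend on the labels at all. Each sum over a fresh label then produces a factor $N-\text{const}$. So the reductions in Lemma 6 and in (4.1) have coefficients that are polynomials in $N^{-1/2}$ and $\sqrt t$. The last assertion follows. $\square$

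*Proof of Corollary 2.* The upper bound in (i) is immediate. For (ii), take $M\ge6D+4$ and use that the functions $\mathcal L_qF$ have bounded derivatives.

For the lower bound in (i), suppose that along some sequence
$$\sup_s|\mathbb P(\zeta_N\le a_Ns+b_N)-F(s)|=o(N^{-2/3}).$$
Then $F(a_Ns+b_N)=F(s)+O(N^{-2/3})$. Evaluating at two points where $F'>0$ gives $a_N-1=O(N^{-2/3})$ and $b_N=O(N^{-2/3})$. Pass to a subsequence on which $N^{2/3}(a_N-1)$, $N^{2/3}b_N$ and $v$ converge. Theorem 1 then gives
$$\Big(\frac{s^2}{20}+as+b\Big)F'(s)+v_*F''(s)=0\qquad(s\in\mathbb R)$$
for some constants $a,b,v_*$.

If $v_*=0$, this forces $F'=0$. If $v_*\ne0$, then $F'$ is a nonzero multiple of the exponential of a cubic polynomial, which is not integrable. Both cases are impossible for a probability density. $\square$

## References

- [AvM] M. Adler, P. van Moerbeke, *Hermitian, symmetric and symplectic random ensembles: PDEs for the distribution of the spectrum*, Ann. of Math. 153 (2001).
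- [Be] R. Berkowitz, *A local limit theorem for cliques in $G(n,p)$*, arXiv:1811.03527.
- [Bo1] F. Bornemann, *Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge*, arXiv:2403.07628.
- [Bo2] F. Bornemann, *Asymptotic expansions of Gaussian and Laguerre ensembles at the soft edge III: Generating functions*, arXiv:2506.18673.
- [Bou] P. Bourgade, *Extreme gaps between eigenvalues of Wigner matrices*, J. Eur. Math. Soc. 24 (2022).
- [BEY] P. Bourgade, L. Erdős, H.-T. Yau, *Edge universality of beta ensembles*, Comm. Math. Phys. 332 (2014).
- [BSX] T. Bucht, K. Schnelli, Y. Xu, *Quantitative Tracy–Widom laws for sparse random matrices*, arXiv:2507.19340.
- [Ch] L. N. Choup, *Edgeworth expansion of the largest eigenvalue distribution function of GUE and LUE*, Int. Math. Res. Not. (2006).
- [EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *The local semicircle law for a general class of random matrices*, Electron. J. Probab. 18 (2013).
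- [EYY] L. Erdős, H.-T. Yau, J. Yin, *Rigidity of eigenvalues of generalized Wigner matrices*, Adv. Math. 229 (2012).
- [FT] P. J. Forrester, A. K. Trinh, *Functional form for the leading correction to the distribution of the largest eigenvalue in the GUE and LUE*, J. Math. Phys. 59 (2018).
- [HK] Y. He, A. Knowles, *Mesoscopic eigenvalue statistics of Wigner matrices*, Ann. Appl. Probab. 27 (2017).
- [JM] I. M. Johnstone, Z. Ma, *Fast approach to the Tracy–Widom law at the edge of GOE and GUE*, Ann. Appl. Probab. 22 (2012).
- [KKP] A. Khorunzhy, B. Khoruzhenko, L. Pastur, *Asymptotic properties of large random matrices with independent entries*, J. Math. Phys. 37 (1996).
- [LS] J. O. Lee, K. Schnelli, *Local law and Tracy–Widom limit for sparse random matrices*, Probab. Theory Related Fields 171 (2018).
- [LMZ] J. Liu, Q. Mao, L. Zhang, *Edgeworth expansions of extreme eigenvalue distributions for random unitary ensembles*, arXiv:2609.39169.
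- [RRV] J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).
- [RV] M. Rudelson, R. Vershynin, *Hanson–Wright inequality and sub-Gaussian concentration*, Electron. Commun. Probab. 18 (2013).
- [SS] A. Sah, M. Sawhney, *Local limit theorems for subgraph counts*, arXiv:2006.11369.
- [SX1] K. Schnelli, Y. Xu, *Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices*, Comm. Math. Phys. 393 (2022).
- [SX2] K. Schnelli, Y. Xu, *Quantitative Tracy–Widom laws for the largest eigenvalue of generalized Wigner matrices*, Electron. J. Probab. 28 (2023), no. 129.
- [TW1] C. Tracy, H. Widom, *Level-spacing distributions and the Airy kernel*, Comm. Math. Phys. 159 (1994).
- [TW2] C. Tracy, H. Widom, *On orthogonal and symplectic matrix ensembles*, Comm. Math. Phys. 177 (1996).
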